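# Tight Step Complexity of Concurrent Task Pools under Arbitrary Atomic Instructions

Claude

*Autonomous unpublished manuscript*

## Abstract

The Chase-Lev deque passes tasks from one producer to many consumers at constant amortized cost. Many designs use fetch-and-add in pursuit of the same cost with many producers. We know of no earlier lower bound that rules this out, because the known bounds either restrict the instruction set or charge for contention.

We prove that no single-word atomic instruction achieves it. Every obstruction-free linearizable queue, stack, deque or bag with $n$ producers and $w$-bit words, $w\ge\log n$, needs $\Omega(\log n/\log w)$ amortized steps per operation. The bound allows arbitrary read-modify-write instructions, randomization and unlimited memory, and it holds with one consumer.

We match it with wait-free FIFO queues: for one consumer from logarithmic word size upward, and for any number of consumers when $w\ge\log^{1+\varepsilon}n$. We also give a queue with $O(\log n)$ worst-case steps from compare-and-swap and fetch-and-add.

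**Keywords:** concurrency, lower bound, queue, work stealing, fetch-and-add, linearizability

## 1 Introduction

### 1.1 Background: From One Deque to a Task Pool

A work-stealing scheduler gives each worker a deque that only this worker fills. Choi [1] verified the Chase-Lev deque [2] against a linearizability specification [3], and asked how such specifications can be used to verify work stealing as a whole.

Taken together, the deques form a pool with many producers. A natural requirement on this pool is that an idle worker finds a task whenever one is waiting. Scanning all deques meets the requirement slowly, and inspecting one random deque does not meet it. A shared queue would meet it, so the basic question is how cheap a shared queue can be.

### 1.2 Problem: Lack of a Lower Bound for Real Instruction Sets

#### Prior Works on Queue Complexity

With one producer, David [4] obtained a wait-free queue with $O(1)$ steps per operation from swap and fetch-and-add (FAA). With $n$ threads, the practical FAA queues [5, 6, 7] take $\Omega(n)$ steps in their worst executions, as observed in [8]. Khanchandani and Wattenhofer [9] reached $O(\sqrt n)$ by introducing new instructions.

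Jayanti and Petrovic [10] reached $O(\log n)$ for one consumer. For many consumers, Naderibeni and Ruppert [8] reached $O(\log^2 n+\log q)$ with compare-and-swap (CAS), where $q$ is the length of the queue.

A lower bound that excludes a constant-step queue needs two properties:

- **Any instruction.** It must cover FAA, and preferably any instruction that hardware might add.
- **Steps only.** It must charge one unit per instruction, however many threads access the same word.

| | Any instruction | Steps only | Unbounded words | Bound |
|---|:-:|:-:|:-:|---|
| Jayanti [11] | ✗ | ✓ | ✓ | $\Omega(\log n)$ |
| Attiya and Fouren [12] | ✗ | ✓ | ✓ | $\Omega(\log\log n)$ amortized |
| Ellen, Hendler and Shavit [13] | ✓ | ✗ | ✓ | $\Omega(n)$ steps and stalls |
| This paper | ✓ | ✓ | ✗ | $\Omega(\log n/\log w)$ amortized |

Our upper bounds show that the dependence on $w$ is necessary.

#### Proof Challenges

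A sequential queue takes constant time, so all of the difficulty must come from asynchrony. Lower bounds for CAS keep threads ignorant of one another. This fails for arbitrary instructions, where every visitor to a word can learn about the earlier visitors.

A second difficulty is that a consumer may return the item of an unfinished push. Each such return is an operation, and so it pays for more searching. We therefore need a schedule in which almost every push stays hidden for many steps.

### 1.3 Our Solution: Matching Lower and Upper Bounds

We call the operations `push` and `take`. Section 2 defines a *pool*, a specification weaker than that of any obstruction-free linearizable queue, stack, deque or bag. Logarithms are to base 2.

**Theorem 1.** *Let $n,w\ge2$ and $w\ge\log n$. For an integer $m\ge w$, put*
$$r=\left\lfloor\frac{\log n}{10\log m}\right\rfloor .$$
*Every pool with $n$ producers and $w$-bit words has a finite execution, with at most $n$ pushes and $2n$ takes, in which either*

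1. *the takes use more than $mn$ steps in total, or*
2. *at least $n/2$ pushes have each used $r$ steps without finishing.*

With $m=w$, this execution has at least $rn/2$ steps and at most $3n$ operations. The amortized step complexity is therefore $\Omega(\log n/\log w)$.

**Theorem 2.** *Let $N\ge n$ bound the number of operations and put $b=\lceil\log(2N+2)\rceil$. Suppose that $w\ge3b$ and that an item fits in a word. There are wait-free linearizable FIFO queues for $n$ producers with the following costs.*

| | Consumers | Steps per operation | Instructions besides read and write |
|---|---|---|---|
| (a) | one | $O(1+\log n/\log w)$ amortized | FAA, swap, fetch-or |
| (b) | any number | $O(\log n)$ worst case | FAA, CAS |
| (c) | any number | $O(1+\log n/\log(w/b))$ worst case | FAA, CAS, fetch-or, fieldwise maximum |

For polynomially many operations, these theorems have three consequences:

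- With logarithmic words, the amortized complexity of a single-consumer queue is $\Theta(\log n/\log\log n)$.
- With $w\ge\log^{1+\varepsilon}n$, the complexity of a general queue is $\Theta(1+\log n/\log w)$, both amortized and in the worst case.
- With logarithmic words and many consumers, CAS and FAA come within a factor $O(\log\log n)$ of every single-word instruction set. We do not close this last gap.

Section 3 proves Theorem 1 when few threads compete for any one word, and Section 4 removes that restriction. Section 5 proves Theorem 2, and Section 6 gives extensions. The proofs are not mechanized.

## 2 Background: Task Pools

### 2.1 The Model

There are producers $1,\dots,n$ and some consumers. Shared memory is a possibly infinite set of $w$-bit cells with fixed initial contents.

In one *step*, a thread chooses a cell $c$ and a function $f:\{0,1\}^w\to\{0,1\}^w$ according to its local state. It atomically replaces the content $z$ of $c$ by $f(z)$ and learns $z$. Just before this step, the thread is *poised on* $c$. Local memory and computation are free. Algorithms are deterministic until Section 6.

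An operation has at least one step. It begins with its first step and finishes with its last. The *amortized step complexity* is the supremum, over nonempty finite executions, of the number of steps divided by the number of operations begun.

### 2.2 Specification

Consider executions in which producer $x$ calls only `push(x)`, at most once, and a single consumer calls `take`. Assume also that no producer moves during a take. A *pool* is an algorithm that obeys three rules in these executions.

- **Take-Terminates.** Every take finishes.
- **Take-Sound.** A take returns either `empty`, or an item whose push has begun and which has not been returned before.
- **Take-Empty.** A take returns `empty` only if the items of all finished pushes have been returned.

Obstruction-freedom gives the first rule, and linearizability gives the other two. The order in which items are returned is unconstrained.

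### 2.3 Intuition

Suppose that many producers are poised on different cells, and we let a sparse random sample of them move. Few cells change, and the consumer rarely finds one that did.

Suppose instead that they are poised on the same cell. We let many of them move in succession, so that only $w$ bits about them remain in memory. They may have learned about one another, but only about their predecessors. We resume them in the same order, so almost everything they can disclose concerns producers that have already been resumed.

Either method hides one step, at the cost of a factor polynomial in $m$ in the number of producers handled together. Nesting the methods hides $\Omega(\log n/\log m)$ steps.

## 3 Lower Bound without Hot Groups

Sections 3.1–3.3 apply to every pool. Only the construction in Section 3.4 makes a simplifying assumption.

Theorem 1 is trivial for $r=0$, so assume $r\ge1$. Then $n\ge m^{10}$ and $m\ge\log n\ge10\log m$. In particular, $m>32$ and $r\le m/10$. Put
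$$L=m^6,\qquad B=m^7,\qquad K=m^9,\qquad U=m^{10}.$$

### 3.1 The Schedule

Give each producer $x$ labels $\ell_1(x),\dots,\ell_r(x)$. All labels are independent and geometric:
$$\Pr[\ell_j(x)=u]=\frac1K\left(1-\frac1K\right)^{u-1}\qquad(u\ge1).$$

Call $1,\dots,U$ the *rounds*, and divide them into $m^3$ intervals of length $B$, called *batches*. For a sequence $v$ of at most $r$ rounds, let $P_v$ be the set of producers whose label sequence starts with $v$.

The execution is $\mathrm{Run}(v)$ for the empty sequence $v$. If $|v|=r$, then $\mathrm{Run}(v)$ lets the consumer call `take` until it returns `empty`. Otherwise the call has *level* $j=|v|+1$.

A call of level $j$ first forms the *groups of $v$*. For each cell $c$, it lists the unfinished members of $P_v$ that are poised on $c$, in increasing order. It cuts this list into consecutive *hot groups* of size $L$, followed by at most one smaller *cold group*. It then proceeds as follows.

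```
for each batch I, in increasing order:
  Hot:    for each hot group g, in increasing order of max g:
            the members x of g with ℓ_j(x) ∈ I take one step each,
            in lexicographic order of (ℓ_j(x), x)
  for each round u ∈ I, in increasing order:
    Cold: the members x of cold groups with ℓ_j(x) = u take one
          step each, in increasing order of x
    Run(vu)
```

We use three facts about this schedule.

- When $\mathrm{Run}(v)$ starts, each member of $P_v$ has finished or has taken exactly $|v|$ steps. No other producer moves during the call. No producer ever takes more than $r$ steps.
- The sets $P_v$ of one level are disjoint, so each level has at most $n/L$ hot groups in total.
- The execution is finite and has at most $n+U^r\le2n$ takes.

Call the execution *cheap* if the consumer takes at most $mn$ steps. Call $x$ a *survivor* if all its labels are at most $U$.

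For a survivor $x$, let $v_j$ be the sequence of its first $j$ labels. Its *phase $j$* starts when $\mathrm{Run}(v_{j-1})$ starts the batch containing $\ell_j(x)$. For $j<r$, this phase ends when phase $j+1$ starts. Phase $r$ ends when $\mathrm{Run}(v_r)$ ends. Let $Z_j$ be the number of survivors whose item is returned during their phase $j$.

By Take-Sound, a survivor's item is not returned before its phase 1. If its push finishes, then by Take-Empty the item is returned by the end of its phase $r$. Hence
$$\#\{\text{survivors that finish}\}\le Z_1+\dots+Z_r. \tag{1}$$

### 3.2 Specification of the Observer

Fix a level $j$ and all labels of the other levels. We bound $Z_j$ using an *observer*, a deterministic procedure that exists only in the proof. It knows the algorithm and the fixed labels, and it receives an *advice* string.

The observer learns about $\ell_j$ through queries $\mathrm{ask}(x,u)$. If $\ell_j(x)>u$, it learns only this fact. Otherwise it learns $\ell_j(x)$, and $x$ becomes *revealed*. Queries about revealed producers are skipped.

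Before each query, the observer declares it either *free* or *paid*, and it assigns a *price* to a paid query. Its *score* is the number of producers revealed by paid queries.

**Lemma 3.** *There are an observer and a set of at most $2^{2n/m^2}$ advice strings, both independent of $\ell_j$, that satisfy the following rules.*

- **Obs-Price.** *For each fixed advice, and conditional on all earlier answers, a paid query reveals its producer with probability at most its price.*
- **Obs-Budget.** *For each advice, the observer makes boundedly many queries, and their prices sum to at most $4n/m^2$.*
- **Obs-Faithful.** *For each value of $\ell_j$ that makes the execution cheap, some advice gives a score of at least $Z_j$.*

### 3.3 Proof of Theorem 1 from the Rules

Fix an advice string. Let $Y_k$ be the score after $k$ queries, and let $p_k$ be the price of query $k$, with $p_k=0$ for a free query. By Obs-Price,
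$$2^{Y_k}\Big/\prod_{i\le k}(1+p_i)$$
is a supermartingale. By Obs-Budget, the final score $Y$ therefore satisfies
$$\mathbb E[2^Y]\le e^{4n/m^2}<2^{6n/m^2}.$$

Markov's inequality gives $\Pr[Y\ge9n/m^2]\le2^{-3n/m^2}$. Take a union bound over the advice strings and apply Obs-Faithful:
$$\Pr[\text{cheap and }Z_j\ge9n/m^2]\le2^{-n/m^2}\le2^{-m}. \tag{2}$$
This holds for every choice of the other labels, so it also holds unconditionally.

A producer fails to survive with probability at most $r(1-1/K)^U\le re^{-m}$. Thus the probability that at least $n/4$ producers fail to survive is at most $4re^{-m}$.

This event and the $r$ events in (2) have total probability at most $5r2^{-m}<1/2$. Suppose that none of them occurs. If the execution is not cheap, the first alternative of the theorem holds. If it is cheap, then by (1) the number of unfinished survivors is at least
$$\frac{3n}4-\frac{9rn}{m^2}\ge\frac{3n}4-\frac nm\ge\frac n2 .$$
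Each of them has taken $r$ steps, which is the second alternative. ∎

### 3.4 Construction of the Observer

For now, assume that no choice of labels produces a hot group. In this case no advice is needed.

The observer replays the execution on a private copy of the memory and the local states. Outside calls of level $j$, all steps belong to smaller levels. Their labels are known, so the observer replays them directly.

On entering a call $\mathrm{Run}(v)$ of level $j$, the observer knows $P_v$ and the groups of $v$. It does not know who moves in line Cold, so it postpones those steps.

To *settle* a group $g$ of $v$ in round $u$, the observer calls $\mathrm{ask}(y,u)$ for every $y\in g$, at price $1/K$ each. It then replays the $j$-th steps of the members with label $u$, in increasing order. Settling a group a second time in the same round does nothing.

During round $u$ of batch $I$, the observer acts as follows.

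- **Opening.** If $j<r$, then whenever $\mathrm{Run}(vu)$ starts a batch $I'$, call $\mathrm{ask}(x,u)$ for free for every $x\in P_v$ with $\ell_{j+1}(x)\in I'$. For each of these producers with $\ell_j(x)=u$, settle the group of $v$ that contains it. A producer in no group has already finished.
- **Access.** Before replaying a step of $\mathrm{Run}(vu)$ on a cell $c$, settle the cold group of $v$ on $c$, if there is one.
- **Return.** When a take returns an item $x\in P_v$, call $\mathrm{ask}(x,\max I)$ at price $B/K$.
- **Closing.** When $\mathrm{Run}(vu)$ ends, call $\mathrm{ask}(x,u)$ for free for every $x\in P_v$. Then replay this round's steps for all unsettled groups. This needs no further queries.

The observer halts rather than exceed $mn$ consumer steps or a total price of $4n/m^2$. We now check the three rules.

**Obs-Budget.** This follows from the two cutoffs, since the numbers of rounds and producer steps are bounded.

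**Obs-Price.** By Closing, every unrevealed member of $P_v$ is known in round $u$ to have label at least $u$. Conditional on the answers so far, the unrevealed labels are independent, and each is constrained only to exceed some threshold. By memorylessness, each possible value has probability at most $1/K$. A settling query covers at most one possible value, and a Return query covers at most $B$.

**Obs-Faithful.** Assume that the execution is cheap. The proof has three parts.

*(i) The replay is exact.* We argue by induction along the replay. Suppose that the copy of memory is correct at the start of round $u$.

Different cold groups act on different cells, so their steps commute. By Access, the postponed steps on a cell are replayed before any later step on that cell. Every replayed step therefore reads its true value.

The only producers that move during a batch $I'$ of $\mathrm{Run}(vu)$ are the members of $P_{vu}$ with $\ell_{j+1}\in I'$. Opening identifies all of them and computes their states. The unfinished ones are in cold groups of $vu$, so the observer knows when they take step $j+1$. Each deeper call in this batch has its entire producer set among them, so the observer can form that call's groups and follow its schedule. If $j=r$, only the consumer moves in $\mathrm{Run}(vu)$.

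After Closing, the copy of memory is correct again.

*(ii) The cutoffs do not stop the replay.* Opening causes at most $n$ settlements in total. Access causes at most one per step, hence at most $mn+rn$. There are at most $n$ Return queries. The total price is at most
$$3mn\cdot\frac LK+n\cdot\frac BK=\frac{4n}{m^2}.$$

*(iii) The score is at least $Z_j$.* Let $x\in P_v$ be a survivor returned in its phase $j$. Let $u^*=\ell_j(x)$ lie in batch $I$.

The return occurs in a round $u\in I$ with $u\le u^*$. If $u=u^*$ and $j<r$, it occurs before $\mathrm{Run}(vu^*)$ starts the batch containing $\ell_{j+1}(x)$. Hence every earlier free query about $x$ had a threshold below $u^*$, and none of them revealed $x$. So $x$ is revealed by a paid query, at the latest by the Return query.

## 4 Full Lower Bound

Hot groups create two problems for the observer. At level $j$, a cell may have too many potential visitors to query them all on each access. At level $j+1$, the schedule depends on which groups are hot, and this depends on members of $P_{vu}$ that are still unrevealed. The advice solves both problems.

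### 4.1 The Advice

The correct advice consists of two lists, each padded to a fixed length.

**Values.** For each hot group $g$ of level $j$ and each batch, record the content of its cell just after the turn of $g$ in line Hot. List these words in execution order. There are at most $(n/L)m^3$ of them, so the number of possible lists is at most
$$2^{wm^3n/L}\le2^{n/m^2}.$$

**Boundaries.** If $j<r$, then for each hot group of level $j+1$, record its largest member $y$, the label $\ell_j(y)$, and the $j$ words that $y$ read in its first $j$ steps. These data determine the cell of the group.

Since $\ell_j(y)\le U\le n$, an entry has at most $n^22^{wj}+1\le2^{m^2}$ possible values, including a blank. There are at most $n/L$ entries, so there are at most $2^{n/m^2}$ possible lists.

Together the two lists give at most $2^{2n/m^2}$ advice strings.

### 4.2 Changes in the Observer

The actions Opening, Access, Return and Closing remain as stated. We make two additions.

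- **Hot groups of level $j$.** When a group $g$ on cell $c$ has its turn in line Hot, the observer makes no query. It saves its copy of $c$ in a variable $\mathrm{val}(g)$, and then overwrites the copy with the next word of the value list. Whenever it later replays the $j$-th step of a member of $g$, by settling or Closing, it applies that step to $\mathrm{val}(g)$.
- **Groups of level $j+1$.** In $\mathrm{Run}(vu)$, the observer selects the boundary entries with $y\in P_v$ and recorded label $u$. Suppose that Opening finds an unfinished producer $x$ poised on $c$. Among the selected entries with cell $c$, the observer looks for the least $y\ge x$. It places $x$ in the hot group with maximum $y$, or in the cold group on $c$ if there is no such $y$.

If incorrect advice makes one of these instructions meaningless, the observer halts.

### 4.3 Proof of the Rules

The proofs of Obs-Budget and Obs-Price did not assume that the replay is exact, so they hold for every advice string. Parts (ii) and (iii) of Obs-Faithful also carry over, since every group has at most $L$ members. It remains to prove part (i) for the correct advice.

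**Memory.** After each turn in line Hot, the value list makes the copy of memory correct. The postponed steps of hot groups never touch this copy. The argument for cold groups therefore applies unchanged.

**Local states.** Consider a hot group $g$ during batch $I$. We claim that, at the start of round $u$, $\mathrm{val}(g)$ is the content its cell had in line Hot after exactly the members of $g$ with labels in $I\cap[1,u)$ had moved.

For the first round of $I$, this is the saved value. In line Hot, the members with label $u$ moved next, consecutively and in increasing order. The observer replays exactly these steps during round $u$, by Closing at the latest. They read their true values, and the claim follows for the next round. In particular, Opening computes true local states.

**Order of steps.** On each cell, the hot groups are consecutive pieces of a sorted list, and the cold group is its tail. The boundary rule therefore assigns every opened producer to its true group. The observer knows the maxima of the hot groups and the labels $\ell_{j+1}$, so it can follow both Hot and Cold at level $j+1$. Deeper calls involve only opened producers, as before.

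This proves Lemma 3 and completes the proof of Theorem 1. ∎

## 5 Matching Upper Bounds

The algorithms below are wait-free, so in linearizability proofs we may first complete all pending operations. Cells initially contain zero unless stated otherwise. Each producer owns a *leaf*, which consists of an array and a length. It appends to the leaf by writing the next array entry and then the new length.

### 5.1 One Consumer

Place the leaves in a $w$-ary tree of height $H=\lceil\log_w n\rceil$. Each internal node has a word with one bit per child.

- **Push.** Obtain a stamp $t=\mathrm{FAA}(\mathit{Clock},1)$. Append the stamp and the item to the leaf. Set the bits on the path to the root with fetch-or, from the bottom up.
- **Take.** Read $\tau=\mathit{Clock}$ and visit the root. Among the collected, unreturned items with stamp below $\tau$, return the one with the least stamp. Return `empty` if there is none.
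- **Visit.** At an internal node, swap its word with zero and visit each child whose bit was set. At a leaf, read the length and collect the new entries into local memory.

Each visit below the root consumes a bit set by a push, and each entry is collected once. The amortized cost is therefore $O(H)$.

*A push that finishes before a take begins is collected by the end of that take.* To see this, we show that each node on its path is visited after the push updates it, and no later than this take. That holds for the root. If it holds for a node, then the first visit after the update finds the bit set. It goes on to visit the child, which the push updated earlier.

For linearizability, extend the execution with takes until every item has been returned. Linearize each take at its read of $\mathit{Clock}$. Let $y_1,y_2,\dots$ be the items in order of return, and let $T_i$ return $y_i$. Linearize the push of $y_i$ just after the latest of the following events, breaking ties by $i$:

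- the FAAs of the pushes of $y_1,\dots,y_i$;
- the linearization points of the empty takes before $T_i$.

These points are ordered by $i$. The point for $y_i$ follows the start of its push and precedes the point of $T_i$. At each empty take, all previously linearized items have been taken.

It remains to check that the push of $y_i$ has not finished before its point. If it finished before the FAA for some $y_k$ with $k<i$, then $T_k$ had $y_i$ available with a smaller stamp. If it finished before an empty take preceding $T_i$, then that take had $y_i$ available. Both cases are impossible. This proves Theorem 2(a). ∎

### 5.2 Many Consumers

We use an ordering tree as in Naderibeni and Ruppert [8], with the double-refresh technique of [10, 14]. We add an index that makes the search costs telescope. Consumers draw positions from rows of tickets, an idea of David [4].

Let $d=2$ for part (b) and $d=\lfloor w/b\rfloor$ for part (c). Place the leaves in a complete $d$-ary tree of height $H=\lceil\log_d n\rceil$. Unused leaves stay empty.

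#### Logs

A *log* is an array $X$ of write-once words, together with an index $\mathit{cur}$. Initially $X[0]=0$, and all later entries are $\bot$, the all-ones word. The entry $X[\mathit{cur}]$ is *current*.

```
advance(X):
  h := cur
  compute a proposal z;  CAS(X[h+1], ⊥, z)
  read X[h] and X[h+1], and publish the side data of entry h+1
  CAS(cur, h, h+1)
```

Logs satisfy three rules.

- **Log-Order.** The proposal stored in $X[h+1]$ was computed after $X[h]$ was stored.
- **Log-Published.** The side data of all entries up to $\mathit{cur}$ have been published.
- **Log-Twice.** After a thread calls `advance` twice, some entry up to $\mathit{cur}$ holds a proposal computed entirely after the first call began.

The first two are immediate. For the third, suppose that the calls read $h$ and $h'$. Then $h'>h$, and afterwards $\mathit{cur}\ge h'+1$. The author of entry $h'+1$ read $\mathit{cur}=h'$ before computing its proposal, and so did this after the first call read $h$.

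#### The Ordering Tree

Each internal node $v$ has a log $X_v$ whose entries are vectors of $d$ counters. Let $\mathrm{len}(v)$ be the sum of its current entry. For a leaf, $\mathrm{len}$ is its length.

In part (b), a proposal is obtained by reading $\mathrm{len}$ of both children. In part (c), it is obtained by reading a word $\mathit{Cnt}_v$ with $d$ fields. A producer arriving at $v$ from child $k$ reads that child's $\mathrm{len}$ and raises field $k$ to at least this value, using fieldwise maximum.

A push appends its item to its leaf and climbs to the root. At each internal node it raises its field, in part (c), and then advances the log twice. Finally, it advances the *gate* log, defined below, twice.

By Log-Order and induction on height, the entries of $X_v$ are componentwise nondecreasing. They define a sequence $\sigma_v$ of items, with positions counted from zero. At a leaf, $\sigma_v$ is the array. At an internal node it is a concatenation of *blocks*. Block $h$ lists, for $k=1,\dots,d$, the items of child $k$ at positions in
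$$[\,X_v[h-1]_k,\;X_v[h]_k\,).$$

Three properties follow.

1. When a push leaves $v$, its item is among the first $\mathrm{len}(v)$ items of $\sigma_v$. This follows from Log-Twice by induction along the path.
2. A block has at most $n$ items. By property 1, a producer's item is in a stored block before its next item is written.
3. A block of an internal child is never split between blocks of its parent. Each counter is a past value of the child's $\mathrm{len}$, which is a boundary between published blocks.

#### Finding an Item

Suppose that a nonempty block $h$ occupies positions $[\alpha,\beta)$ of $\sigma_v$. Its *scale* is $i=\lfloor\log_d(\beta-\alpha)\rfloor$, which is at most $H$. Its side data are the assignments
$$\mathit{Idx}_v[i][z]:=h\qquad\text{for all integers }z\text{ with }zd^i\in[\alpha,\beta).$$

These are at most $d$ consecutive entries, and different blocks use different entries. Publishing takes at most two writes in part (b). In part (c), entries are packed $d$ to a word, and it takes at most two fetch-ors. Publishing again changes nothing.

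The procedure $\mathrm{find}(p)$ returns the item at a position $p<\mathrm{len}(\mathrm{root})$. It starts at the root with $i=H$. At an internal node $v$ it proceeds as follows.

- Read $\mathit{Idx}_v[i][z]$ for $z=\lfloor p/d^i\rfloor$ and $z=\lfloor p/d^i\rfloor+1$. For each nonzero result $h$, read $X_v[h-1]$ and $X_v[h]$ to test whether block $h$ contains $p$.
- If no such block is found, decrease $i$ and repeat.
- Otherwise, compute the child and the position within it from the two vectors. Descend to that child, keeping $i$.

At a leaf it reads the item.

An interval of length at least $d^i$ that contains $p$ also contains one of the two inspected multiples of $d^i$. So the block is found when $i$ equals its scale. By property 3, the block needed in an internal child is published and has no larger scale. Hence there are at most $H$ decrements and $H$ descents in total, and `find` takes $O(H)$ steps.

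#### The Gate

The gate is a log of triples $(\mathit{end},\mathit{row},\mathit{base})$. Given entry $h=(e,\rho,a)$, a proposer reads $e'=\mathrm{len}(\mathrm{root})$ and $t=\mathit{Ticket}[\rho]$. It proposes
$$(e',\rho,a)\quad\text{if }a+t\le e,\qquad\qquad(e',h+1,e)\quad\text{otherwise.}$$

If the stored entry changes the row, its side data are $\mathit{Final}[\rho]:=e$. Row $\rho$ *closes* when that entry becomes current. Ends and row numbers never decrease.

```
take:
  (e, ρ, a) := current gate entry
  p := a + FAA(Ticket[ρ], 1)
  advance the gate twice
  if the current row is not ρ and p ≥ Final[ρ]: return empty
  return find(p)
```

Both operations take $O(H)$ steps. Every stored counter or index is at most $2N$, so it fits in $b$ bits and is not all ones.

#### Linearizability

*A take succeeds exactly when its position $p$ is below the largest end in its row.* If the take sees its row closed, this is the test against $\mathit{Final}$. Otherwise, Log-Twice gives an entry whose author read $t>p-a$ and kept the row, so $p<a+t\le e$ for that author's $e$. In either successful case, the current end exceeds $p$ before `find` starts.

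When row $\rho$ closes, all positions from its base up to $\mathit{Final}[\rho]-1$ have already been drawn. The next row has base $\mathit{Final}[\rho]$, and its tickets are drawn after the closing. Thus the successful takes draw positions $0,1,2,\dots$ in this order.

Let $E_p$ be the step at which the current end first exceeds $p$. We choose the following linearization points.

- The push at position $p$ of $\sigma_{\mathrm{root}}$ is linearized at $E_p$. This is after it wrote its item. By property 1 and Log-Twice, it is no later than its last step.
- The successful take with position $p$ is linearized at the later of its FAA and $E_p$. As shown above, this is before it calls `find`.
- An empty take is linearized just before its row closes. This lies within the take, which first saw the row current and later saw it closed.

At a shared point, pushes come first, and remaining ties are broken by position.

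Pushes and successful takes are then both ordered by position, and each take follows the push of its item. Just before row $\rho$ closes, the linearized pushes are exactly those below $\mathit{Final}[\rho]$. All their takes have been linearized, so the queue is empty at that point. This proves Theorem 2(b) and (c). ∎

## 6 Lower Bound in Extended Settings

### 6.1 Work-Stealing Schedulers

Consider $n$ deques with any auxiliary shared structure, and regard an idle worker's search for a task as `take`. If the search obeys the three rules of Section 2.2, the system is a pool.

**Corollary 4.** *Suppose that every push of a pool takes at most $t$ steps, and that $m=\lfloor n^{1/(10t)}\rfloor\ge w$. Then in some execution the takes average more than $m/2$ steps.*

*Proof.* For this $m$ we have $r\ge t$, which excludes the second alternative of Theorem 1. ∎

With $w=n^{o(1)}$, constant-time pushes therefore force searches of $n^{\Omega(1)}$ steps. A scheduler specification cannot promise both constant cost and that a waiting task is always found. This is consistent with [1], which treats a single owner and permits a steal to fail.

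### 6.2 Randomization and Relaxed Memory

Our schedule consults only its labels, the cells on which threads are poised, and the results of finished operations. It is therefore a legal adaptive adversary.

Suppose that a randomized algorithm obeys the three rules with probability one. There are countably many label choices, so almost every fixing of the coin flips obeys the rules in all executions of our schedule. The proof uses the rules only in these executions. Hence the conclusion of Theorem 1 holds with probability at least $1/2$.

All our executions are sequentially consistent. The theorem thus also holds in every relaxed memory model that permits such executions, even if fences are free.

### 6.3 Instructions on Two Words

The restriction to one cell per step is necessary. Suppose that an instruction can exchange the contents of two arbitrary cells.

A producer creates a node whose link points to the node itself, and exchanges that link with the head of a shared list. The consumer takes items from a private list. When that list runs out, it detaches the shared list by swapping the head with null. This is a pool with $O(1)$ steps per operation.

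Double-width CAS on an aligned pair of words does not escape the bound, since it only doubles $w$.

## 7 Conclusion

### 7.1 Summary

Collecting tasks from $n$ asynchronous producers costs $\Omega(\log n/\log w)$ amortized steps under every single-word instruction set. Wait-free FIFO queues attain this bound for one consumer, and for many consumers when words are slightly longer than logarithmic. Constant cost of the kind offered by the Chase-Lev deque thus depends on having few producers.

### 7.2 Related Work

Attiya et al. [15] and Castañeda et al. [16] show that certain objects must use fences or atomic instructions. Those results concern which instructions must occur. Ours counts steps when all single-word instructions are available. Bender et al. [17] study delays caused by contention, which we do not charge.

The geometric time scales in our schedule recall the chronogram method of Fredman and Saks [18], although here the hidden information is the schedule itself. Combining an exponential tail bound with a union bound over advice is a standard technique in query complexity.

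Ellen and Woelfel [19] earlier reduced the cost of fetch-and-increment from $O(\log^2 n)$ to $O(\log n)$. Theorem 2(b) makes a similar improvement for queues. Unlike the queue of [8], it uses FAA as well as CAS, and we give no bounded-space version.

### 7.3 Future Work

With many consumers and $w=\Theta(\log n)$, the complexity lies between $\log n/\log\log n$ and $\log n$. It also remains open whether randomization gives constant expected cost against an adversary that cannot see pending addresses.

Our lower bound is asymptotic. Its constants would need substantial improvement to constrain present-day machines. Finally, the queues of Section 5 are natural candidates for memory reclamation and for mechanized verification in the style of [1].
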